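\documentclass[onecolumn,fleqn,12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\supp}{supp}
\newtheorem{Def}{Definition}
\newtheorem{Ass}[Def]{Assumption}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\theoremstyle{definition}
\newtheorem{Rmk}{Remark}
\newtheorem{Exm}[Rmk]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\mathbf{r}}

\title{Non-existence of wave operators for threshold channels of many-body Schr\"odinger equations with long-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$-body Schr\"odinger operators whose pair potentials decay like $|x|^{-\mu}$. For $\mu>\sqrt3-1$, every bound state of a subsystem is known to have a modified wave operator. For every $\mu<\sqrt3-1$ and in every dimension, we construct a three-body system with a zero-energy pair bound state that has none, whatever the modifier. We also determine how fast a bound state must decay to guarantee existence: the critical weight exponent is $(2-2\mu-\mu^2)/(2+2\mu)$.
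\end{abstract}

\section{Introduction}

We show in this paper that the modified wave operators of long-range many-body scattering theory need not exist. The exponent $\sqrt3-1$ in the existence theorem of Derezi\'nski \cite{De} cannot be lowered. Below this exponent, we find the optimal power decay of the cluster eigenfunction that guarantees existence.

Consider $N$ particles with masses $m_j>0$ and positions $\br_j\in\R^d$, $d\ge1$. Let $X=\{\sum m_j\br_j=0\}$, with the Euclidean norm $(2\sum m_j|\br_j|^2)^{1/2}$, and set
\[
H=-\Delta+\sum_{i<j}V_{ij}(\br_i-\br_j)\quad\text{on }L^2(X).
\]
We denote by $\Gamma^m$ the set of real smooth functions $V$ with $|\del^\alpha V(x)|\le C_\alpha\langle x\rangle^{m-|\alpha|}$ for all $\alpha$.

\begin{Ass}\label{ass}
There is $\mu\in(0,1)$ such that $V_{ij}\in\Gamma^{-\mu}$ for all $i<j$.
\end{Ass}

A decomposition $a$ of the particles into at least two clusters gives an orthogonal splitting $X=X^a\oplus X_a$. We write $x\in X^a$ for the internal coordinates and $y\in X_a$ for the intercluster coordinates. Then
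\[
H=H^a-\Delta_y+I_a(x,y),
\]
where $H^a$ acts on $L^2(X^a)$ and $I_a$ is the sum of the potentials between different clusters. A \emph{channel} is a triple $(a,E,\psi)$ with $H^a\psi=E\psi$ and $\|\psi\|=1$. Let $X_a'$ be the set of $y\in X_a$ for which the centers of the clusters are distinct.

\begin{Def}\label{mod}
A real function $S(t,\xi)$ is called a modifier if there are $\delta>0$ and an open set $\mathcal O\subset X_a'$ of full measure with the following property. For $\xi$ in any compact subset of $\mathcal O$ and for large $t$, $S$ is smooth and
\begin{gather*}
\del_tS=|\xi|^2+I_a(0,\nabla_\xi S)+O(t^{-1-\delta}),\qquad
|\del_\xi^\alpha(S-t|\xi|^2)|\le C_\alpha t^{1-\mu}.
\end{gather*}
\end{Def}

\begin{Exm}
If $\mu>1/2$, Dollard's function $t|\xi|^2+\int_1^tI_a(0,2t'\xi)dt'$ is a modifier. For any $\mu>0$, exact solutions of the Hamilton--Jacobi equation with these bounds are constructed in \cite{Ho} and \cite{DG} for potentials in $\Gamma^{-\mu}$. To use them here, exhaust $X_a'$ up to a null set by disjoint open cubes with closures in $X_a'$. For each cube, cut off $I_a(0,\cdot)$ to a conic neighborhood of it.
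\end{Exm}

The wave operator of the channel is the limit
\begin{equation}\label{wo}
\Omega f=\lim_{t\to\infty}e^{itH}\big(\psi\otimes e^{-itE-iS(t,D_y)}f\big),\qquad f\in L^2(X_a).
\end{equation}
We discuss only $t\to+\infty$, since the other direction follows by complex conjugation. We set
\[
s=s(\mu)=\frac{2-2\mu-\mu^2}{2+2\mu}.
\]
This number is positive exactly when $\mu<\sqrt3-1$.

Our main results are the following two theorems.

\begin{Thm}\label{main}
Let $N=3$ and $a=\{\{1,2\},\{3\}\}$, with any dimension and any masses.

{\rm(i)} Let $0<\mu<\sqrt3-1$. There are potentials satisfying Assumption \ref{ass} and a channel $(a,0,\psi)$ with
\begin{equation}\label{tail}
\|\one_{\{|x|>R\}}\psi\|\le CR^{-s},\qquad R\ge1,
\end{equation}
such that every nonzero $\Psi\in L^2(X)$ satisfies
\begin{equation}\label{empty}
\limsup_{t\to\infty}\ \operatorname{dist}\big(e^{-itH}\Psi,\ \psi\otimes L^2(X_a)\big)>0 .
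\end{equation}
In particular, $e^{itH}(\psi\otimes U(t)f)$ has no norm limit, for any $f\ne0$ and any family of isometries $U(t)$ of $L^2(X_a)$.

{\rm(ii)} The same holds for $\mu=\sqrt3-1$ if an additional factor $\log(2+|x|)$ is allowed in the bounds on $V_{23}$ and its derivatives.
\end{Thm}

\begin{Thm}\label{exist}
Let $N\ge2$, and suppose Assumption \ref{ass} holds with $0<\mu\le\sqrt3-1$. Let $(a,E,\psi)$ be a channel with
\begin{equation}\label{dini}
\int_1^\infty R^{s}\,\|\one_{\{|x|>R\}}\psi\|\,\frac{dR}{R}<\infty .
\end{equation}
Then the limit \eqref{wo} exists for every modifier $S$ and every $f$. The operator $\Omega$ is an isometry, and $e^{itH}\Omega=\Omega e^{it(E-\Delta_y)}$.
\end{Thm}

\begin{Rmk}
Condition \eqref{dini} holds if $\langle x\rangle^{s'}\psi\in L^2$ for some $s'>s$. By \eqref{tail}, it cannot be replaced by boundedness of $R^s\|\one_{\{|x|>R\}}\psi\|$. Adding free particles extends Theorem \ref{main} to all $N\ge3$.
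\end{Rmk}

\begin{Rmk}
We do not decide whether all wave operators exist for $\mu=\sqrt3-1$ when no logarithmic factor is allowed. The potentials in Theorem \ref{main} are not spherically symmetric.
\end{Rmk}

The book \cite{DG} is a general reference for the subject, and we recall only the results closest to ours. Modified wave operators were introduced by Dollard \cite{Do}. H\"ormander \cite{Ho} proved their existence for two particles and every $\mu>0$, using exact solutions of the Hamilton--Jacobi equation. Existence and asymptotic completeness for $\mu>\sqrt3-1$ are due to Enss \cite{En} for three particles and to Derezi\'nski \cite{De} for all $N$. Derezi\'nski's theorem makes no assumption on the decay of $\psi$.

For smaller $\mu$, three-body completeness has been proved under further conditions on the potentials, see G\'erard \cite{Ge} and Skibsted \cite{Sk1}. Yafaev \cite{Ya2} found systems with $\mu<1/2$ for which completeness fails because of additional channels. Existence is known for all $\mu>0$ if $\psi$ decays fast enough, see \cite[Chapter 6]{DG} and \cite[Section 2]{Sk2}. A direct application of Cook's method requires $\langle x\rangle^{s'}\psi\in L^2$ with $s'>1-\mu$, and we note that $s(\mu)<1-\mu$. If $E$ is not a threshold of $H^a$, then $\psi$ decays exponentially \cite{FH}. Thus the question concerns threshold eigenvalues. We know of no earlier example under Assumption \ref{ass} of a channel without a wave operator.

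We now describe the mechanism and the plan of the proof. Suppose a zero-energy eigenfunction has a small part, of norm $\eps$, in a well of size $R$ and depth $R^{-\mu}$. The well is crossed in time $T=R^{1+\mu/2}$, and its levels have spacing about $1/T$. An electric field of size $1/(RT)$ can therefore bring one of these levels into resonance with $\psi$. The state then oscillates between $\psi$ and the well, with period about $T/\eps$. A departing third particle can supply this field for a time $(RT)^{1/(1+\mu)}=TR^{s}$. This suffices when $\eps\ge R^{-s}$.

In Section \ref{s21} we study an ordinary differential equation with one barrier, using Liouville--Green estimates (see \cite{Ol}). In Section \ref{s22} we place barriers along a sparse sequence, as in Pearson's potentials \cite{Pe}, and tune their positions and the fields by Sturm's theorem. In Section \ref{s23} we transplant the solutions to $\R^d$ as narrow beams (Theorem \ref{onebody}). As in \cite{NW}, the potential is read off from the eigenfunction.

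In Section \ref{s3} we prove Theorem \ref{main}. There the force exerted by the third particle is exactly constant on large shells. In Section \ref{s4} we prove Theorem \ref{exist} by Cook's method, cutting off $\psi$ at a growing radius. The cut-off error is controlled by a virial estimate with Yafaev's convex function \cite{Ya1}. This estimate is a stationary counterpart of the bounds on the size of a cluster in \cite{En,De}.

\medskip
\noindent\textbf{Notations.} The constants $c,C>0$ never depend on the index $k$ or on $t$. We write $A\asymp B$ if $cB\le A\le CB$. Inner products are antilinear in the first argument. We fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For a real $C^1$ function $w$ of one variable we put $[w]=(w^2+w'^2)^{1/2}$.

\section{Zero-energy eigenfunctions}

This section constructs the potential $V_{12}$. We assume $0<\mu\le\sqrt3-1$ and set
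\[
\beta=1-\mu/2,\qquad n=(1+\mu)/\beta .
\]
Note that $1/2<\beta<1$ and $0\le s<\beta$.

\subsection{Solutions across a single barrier}\label{s21}

Fix $Q\in C^\infty(\R;[-1,1])$ with $Q=-1$ outside $(1,5)$ and $Q=1$ on $[5/2,3]$, whose only zeros are simple zeros at $2$ and $4$. Given $\Lambda\ge0$ and a large number $b$, we consider real solutions of
\begin{equation}\label{ode}
w''=(Q(\tau/b)+p(\tau))w,\qquad b\le\tau\le5b,
\end{equation}
where $p$ is continuous and $0\le p\le\Lambda/b$. We put $\ell=b^{1/3}$. Constants in this subsection do not depend on $b$, $p$ or $w$.

\begin{Lem}\label{LG}
The following holds for large $b$.

{\rm(i)} Let $(\tau_0,\tau_1)$ be $(2b,b)$ or $(4b,5b)$, and let $J$ be the interval between these points. Then
\begin{gather*}
\ell^{-1}w(\tau_0)^2+\ell\,w'(\tau_0)^2\asymp[w](\tau_1)^2,\\
\sup_Jw^2\le C\ell\,[w](\tau_1)^2,\qquad \int_Jw^2\le Cb\,[w](\tau_1)^2 .
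\end{gather*}

{\rm(ii)} If $w(4b)=0$, then $\int_b^{4b}w^2\le Cb\,[w](b)^2$, and $[w]\le e^{-b/3}[w](b)$ on $[3b,4b]$.
\end{Lem}

\begin{proof}
(i) Write $Q_b=Q(\cdot/b)$ and $P=(Q_b^2+\ell^{-4})^{1/4}$. On $J$ we have $Q_b\le0$ and
\begin{gather*}
P\ge c\ell^{-1}(1+|\tau-\tau_0|/\ell)^{1/2},\qquad |Q_b+P^2|\le\ell^{-4}P^{-2},\\
|P'|\le C\ell^{-3}P^{-1}\le CP^2,\qquad |P''|\le C\ell^{-6}P^{-3}.
\end{gather*}
The first bound gives $\int_J\ell^{-4}P^{-3}\le C$ and $\int_JP^{-1}\le Cb$.

Set $Z=P^{1/2}w$ and $\mathcal E=Z^2+(Z'/P)^2$. Since $|P'|\le CP^2$, we have $\mathcal E\asymp Pw^2+P^{-1}w'^2$. By \eqref{ode},
\[
\mathcal E'=2\mathcal R\,Z\,Z'/P,\qquad \mathcal R=P^{-1}(Q_b+P^2+p)-P^{-1/2}(P^{-1/2})''.
\]
Here $|\mathcal R|\le C\ell^{-4}P^{-3}+\Lambda b^{-1}P^{-1}$, so $\int_J|\mathcal R|\le C$. By Gronwall's inequality, $\mathcal E\asymp\mathcal E(\tau_1)$ on $J$. As $P(\tau_0)=\ell^{-1}$ and $P(\tau_1)\asymp1$, the three assertions follow.

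(ii) The coefficient in \eqref{ode} is nonnegative on $[2b,4b]$. We may therefore assume that $w$ is positive, convex and decreasing on $[2b,4b)$. Integration by parts and (i) give
\[
\int_{2b}^{4b}Q_bw^2\le-w(2b)w'(2b)\le C[w](b)^2 .
\]
The part of $[2b,4b]$ where $Q_b\le\ell^{-2}$ has length at most $C\ell$, and there $w^2\le w(2b)^2\le C\ell[w](b)^2$. Hence $\int_{2b}^{4b}w^2\le C\ell^2[w](b)^2$. With (i), this proves the first bound.

On $[5b/2,3b]$ we have $w''\ge w$. Thus
\[
w(3b)\cosh(b/2)+|w'(3b)|\sinh(b/2)\le w(5b/2)\le C\ell^{1/2}[w](b).
\]
Since $w$ and $|w'|$ decrease on $[3b,4b]$, the second bound follows.
\end{proof}

The next lemma shows that a second solution grows only by the reciprocal of the factor by which the first one decays.

\begin{Lem}\label{pair}
There is a constant $C_1$ with the following property. Let $C_0>0$, and let $b$ be large depending on $C_0$. Suppose $u,v$ solve \eqref{ode} with $p=0$, and
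\[
u'v-uv'=1,\qquad u(4b)=0,\qquad [u](b)\,[v](b)\le C_0 .
\]
Then
\[
[u](5b)\le e^{-b/4}[u](b),\qquad [u](5b)\,[v](5b)\le C_1,\qquad \sup_{[b,5b]}|v|\le \frac{C_1b^{1/6}}{[u](5b)} .
\]
\end{Lem}

\begin{proof}
Let $\alpha=|u'(4b)|$. By Lemma \ref{LG}, $[u](5b)\asymp\ell^{1/2}\alpha$ and $\alpha\le e^{-b/3}[u](b)$. This gives the first bound.

The Wronskian gives $|v(4b)|=1/\alpha$. On $[b,2b]$ we have $|v|\le C\ell^{1/2}C_0/[u](b)\le1/\alpha$ for large $b$. Since $v^2$ is convex on $[2b,4b]$, we get $|v|\le1/\alpha$ on $[b,4b]$. Hence $|v''|\le C\ell^{-2}/\alpha$ on $[4b-\ell,4b]$, and Taylor's formula gives $|v'(4b)|\le C/(\ell\alpha)$. Now Lemma \ref{LG}(i) yields $[v](5b)\le C\ell^{-1/2}/\alpha$, and $|v|\le C/\alpha$ on $[4b,5b]$. The other two bounds follow.
\end{proof}

\subsection{Solutions across a sparse sequence of barriers}\label{s22}

Fix $q_0\in C^\infty(\R;[-1,0])$ with $q_0=0$ on $(-\infty,2]$ and $q_0=-1$ on $[3,\infty)$. Fix a real $\theta\in C_0^\infty(1,2)$ with $\int\theta=1$. For a sequence with $b_1\ge100$ and $b_{k+1}\ge b_k^2$, set
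\[
q(\tau)=q_0(\tau)+\sum_{k\ge1}\big(1+Q(\tau/b_k)\big).
\]
Then $(\tau\del_\tau)^jq$ is bounded for every $j$, and $q=-1$ on $[5b_{k-1},b_k]$. Here $5b_0$ stands for $3$. Let $u,v$ be the solutions of
\[
u''=qu,\qquad -v''+qv=\theta,\qquad u=1\ \text{and}\ v=0\ \text{for }\tau\le1 .
\]
They satisfy $u'v-uv'=1$ for $\tau\ge2$. We write
\[
A_k=[u](b_k),\quad R_k=b_k^{1/\beta},\quad T_k=R_k^{1+\mu/2}=b_kR_k^{\mu},\quad
\eps_k=\begin{cases}R_k^{-s}&\text{if }s>0,\\ 2^{-k}&\text{if }s=0.\end{cases}
\]

\begin{Prop}\label{chain}
The sequence $b_k$ can be chosen so that the following holds.

{\rm(i)} $b_{k+1}\ge e^{cb_k}$ and $T_kA_k^2\asymp\eps_k^2$.

{\rm(ii)} $\int_{5b_{k-1}}^{5b_k}u^2\le Cb_kA_k^2$, and $[u]\le e^{-b_k/3}A_k$ on $[3b_k,4b_k]$.

{\rm(iii)} For each $k\ge2$ there is $\lambda_k\in(0,Cb_k^{-n-1}]$ such that the solution $w_k$ of
\begin{equation}\label{wk}
-w''+\big(q+\lambda\tau^n\one_{\{\tau>5b_{k-1}\}}\big)w=\theta,\qquad w=0\text{ for }\tau\le1,
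\end{equation}
with $\lambda=\lambda_k$ satisfies $\int_0^{4b_k}w_k^2\le Cb_kA_k^{-2}$, and $[w_k]\le Ce^{-b_k/3}A_k^{-1}$ on $[3b_k,4b_k]$.
\end{Prop}

\begin{proof}
We use the following principle twice. Let a solution depend continuously on a parameter, with fixed nonzero Cauchy data at $5b_{k-1}$. Its zeros beyond this point are simple. So their number in $(5b_{k-1},4b_k]$ can change only at a parameter value for which the solution vanishes at $4b_k$.

(i) Suppose $b_1,\dots,b_{k-1}$ are fixed, and let $b_*\ge\max(100,5b_{k-1})$. For $b_k=b_*$, the function $u$ has at most $4b_*/\pi+1$ zeros in $(5b_{k-1},4b_k]$, because $q\ge-1$. For $b_k=6b_*$ it has at least $5b_*/\pi-1$. Hence
\begin{equation}\label{tune}
u(4b_k)=0\quad\text{for some }b_k\in[b_*,6b_*].
\end{equation}
Note that $A_k=[u](5b_{k-1})$ does not depend on the choice of $b_k$.

Let $C_0=\max\{C_1,[u](3)[v](3)\}$, and choose a large $b_1$ by \eqref{tune}. Suppose $b_k$ has been chosen with $u(4b_k)=0$ and $A_k[v](b_k)\le C_0$. Lemma \ref{pair} gives
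\begin{equation}\label{AB}
A_{k+1}\le e^{-b_k/4}A_k,\qquad A_{k+1}[v](5b_k)\le C_0 .
\end{equation}
As a function of $b_{k+1}$, the quantity $\eps_{k+1}T_{k+1}^{-1/2}$ is a fixed negative power, multiplied by $2^{-k-1}$ if $s=0$. Let $b_*$ be the value of $b_{k+1}$ at which it equals $A_{k+1}$. We have $A_{k+1}\le e^{-b_k/4}A_1$ and $b_k\ge kb_1$. So if $b_1$ is large enough, then $b_*\ge e^{cb_k}\ge b_k^2$. Choose $b_{k+1}\in[b_*,6b_*]$ by \eqref{tune}. Since $[v]$ is constant on $[5b_k,b_{k+1}]$, the induction continues, and (i) holds.

(ii) This follows from Lemma \ref{LG} and $A_{k+1}\le A_k$.

(iii) Write $b=b_k$ and $\Lambda_0=20\pi\cdot2^n$. We compare the solutions of \eqref{wk} for $\lambda=0$ and $\lambda=\Lambda_0b^{-n-1}$. In $(b/2,b]$ the first has at least $b/(2\pi)-1$ zeros. By Sturm's theorem the second has at most
\[
\frac b{2\pi}\Big(1-\frac{20\pi}b\Big)^{1/2}+1\le\frac b{2\pi}-4 .
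\]
In each of $(5b_{k-1},b/2]$ and $(b,4b]$, the second has at most one zero more than the first. The total numbers of zeros therefore differ, and $w_k(4b)=0$ for some $\lambda_k\in[0,\Lambda_0b^{-n-1}]$. We have $\lambda_k\neq0$, because $u(4b)=0$ forces $v(4b)\ne0$.

On $[0,5b_{k-1}]$ we have $w_k=v$. By \eqref{AB} and the last bound in Lemma \ref{pair}, $|v|\le Cb_{k-1}^{1/6}/A_k$ there. This interval thus contributes at most $Cb_{k-1}^{4/3}A_k^{-2}\le CbA_k^{-2}$ to the integral. On $[5b_{k-1},b]$ we have $|([w_k]^2)'|\le\Lambda_0b^{-1}[w_k]^2$, so $[w_k]\le C/A_k$ by \eqref{AB}. On $[b,4b]$ we apply Lemma \ref{LG}(ii) with $\Lambda=5^n\Lambda_0$.
\end{proof}

\subsection{Eigenfunctions in $\R^d$}\label{s23}

The following lemma reduces a Schr\"odinger equation in $\R^d$ exactly to the equation of Section \ref{s22}.

\begin{Lem}\label{lift}
There are continuous functions $\tau,\zeta\ge0$ and a smooth function $\rho>0$ on $\R^d$ with the following properties. The function $\tau$ is smooth and has no critical points in $\{\tau>0\}$, and
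\[
V:=\rho^{-1}\Delta\rho+|\nabla\tau|^2q(\tau)\in\Gamma^{-\mu}.
\]

{\rm(i)} If $G\in H^2_{\rm loc}(\R)$ is constant on $(-\infty,1]$, then
\[
(-\Delta+V)(\rho\,G(\tau))=\rho\,|\nabla\tau|^2(-G''+qG)(\tau).
\]

{\rm(ii)} On $\{\tau\ge1\}$ we have $|\nabla\tau|\le C$ and
\[
|x|\le C\tau^{1/\beta}(1+\zeta)^2,\qquad
\big|x_1-\beta^{-2}\tau^n|\nabla\tau|^2\big|\le C\tau^{1/\beta-1}(1+\zeta)^3 .
\]

{\rm(iii)} On $\{\tau\le1\}$ we have $\rho\le Ce^{-c|x|^\beta}$. For every $j\ge0$ and measurable $G$,
\[
\|\one_{\{\tau>1\}}(1+\zeta)^j\rho\,G(\tau)\|^2\le C_j\int_1^\infty|G(\tau)|^2\tau^{\mu/\beta}d\tau .
\]

{\rm(iv)} $\int\rho^2|\nabla\tau|^2\theta(\tau)\,dx>0$.
\end{Lem}

\begin{proof}
Let $r=|x|$ and $z=x_1/r$. Define
\begin{gather*}
\eta=\beta^2\,\frac{1-z}{1+z},\qquad \tau=r^\beta e^{-\eta},\qquad \zeta=r^\beta(1-z)e^{z/2},\\
M=\tau^{-1}r^{2-d+\beta(d-1)/2}e^{(d-1)z/4}(1+z)^{(5-d)/2},
\end{gather*}
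with $\tau=0$ where $z=-1$ or $x=0$. With $\chi_+(t)=1-\chi(2t)$, we set
\[
2\log\rho=\chi_+(\tau)\log M-\chi_+(r)\zeta .
\]
Thus $\rho^2=Me^{-\zeta}$ on $\{\tau\ge1\}$. From $\nabla r\cdot\nabla z=0$ and $|\nabla z|^2=(1-z^2)/r^2$ we obtain
\begin{equation}\label{grad}
\nabla\tau\cdot\nabla\zeta=0,\qquad |\nabla\tau|^2=\beta^2r^{-\mu}e^{-2\eta}\Theta,\qquad \Theta=1+\frac{4\beta^2(1-z)}{(1+z)^{3}} .
\end{equation}
Considering $z\ge0$ and $z\le0$ separately, we also find
\begin{equation}\label{comp}
\tau\le r^\beta\le C(\tau+\zeta),\qquad 1-z\le C\zeta/\tau .
\end{equation}

We first check the bounds on $V$. On $\{\tau\ge1/2\}$ we have $(1+z)^{-1}\le C\log(2+r)$. Hence the derivatives of order $j$ of $\chi_+(\tau)\log M$ are $O(r^{-j})$ times a power of $\log(2+r)$. So $\log\rho\in\Gamma^\beta$, and
\[
\rho^{-1}\Delta\rho=|\nabla\log\rho|^2+\Delta\log\rho\in\Gamma^{2\beta-2}=\Gamma^{-\mu}.
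\]
In $|\nabla\tau|^2q(\tau)$, each differentiation produces a factor $O(r^{-1}(1+z)^{-2})$, because all $(\tau\del_\tau)^jq$ are bounded. All negative powers of $1+z$ are absorbed by the factor $e^{-2\eta}$ in \eqref{grad}. Thus $V\in\Gamma^{-\mu}$.

Let $d\ge2$, and let $\omega\in S^{d-2}$ be the direction of $(x_2,\dots,x_d)$. The ratio $\zeta/\tau$ is a strictly decreasing function of $z\in(-1,1)$ with range $(0,\infty)$. So $(\tau,\zeta,\omega)$ are orthogonal coordinates off the $x_1$-axis, with $\tau,\zeta\in(0,\infty)$. We have
\[
dx=r^{d-1}(1-z^2)^{(d-3)/2}dr\,dz\,d\omega,\qquad
d\tau\,d\zeta=\frac{\beta\tau\zeta(1+z)}{2r(1-z)}\,\Theta\,dr\,dz .
\]
Combining these with \eqref{grad} gives, on $\{\tau>1\}$,
\begin{equation}\label{meas}
\rho^2|\nabla\tau|^2dx=d\tau\,d\nu,\qquad d\nu=2\beta e^{-\zeta}\zeta^{(d-3)/2}d\zeta\,d\omega .
\end{equation}
For $d=1$ we have $\tau=x^\beta$, $\zeta=0$ and $M=4x^{1-\beta}$ on $\{\tau>0\}$. Then \eqref{meas} holds with $\nu$ a point mass. In both cases (iv) follows.

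For $\varphi\in C_0^\infty(\{\tau>1\})$, orthogonality and \eqref{meas} give
\[
\int\rho^2\nabla\tau\cdot\nabla\varphi\,dx=\int\del_\tau\varphi\,d\tau\,d\nu=0 .
\]
Hence $\operatorname{div}(\rho^2\nabla\tau)=0$ on $\{\tau>1\}$, which implies (i).

The first two bounds in (ii) follow from \eqref{grad} and \eqref{comp}. For the third, note that
\[
x_1-\beta^{-2}\tau^n|\nabla\tau|^2=r\big(z-\Theta e^{-(2+n)\eta}\big).
\]
The bracket is a Lipschitz function of $z\in[-1,1]$ vanishing at $z=1$, so \eqref{comp} applies.

On $\{\tau\le1\}$ and for large $r$, we have $\zeta\ge cr^\beta$ and $\chi_+(\tau)\log M=O(\log r)$. This gives the first bound in (iii). The second follows from \eqref{meas}, since $|\nabla\tau|^{-2}\le Cr^2\tau^{-2}\le C\tau^{\mu/\beta}(1+\zeta)^4$.
\end{proof}

With $V$ as in Lemma \ref{lift} and $k\ge2$, we set
\[
F_k=\beta^2\lambda_k,\qquad L_k=T_k/\eps_k,\qquad h=-\Delta+V,\qquad h_k=h+F_kx_1 .
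\]
Since $b_k^{n+1}=R_kT_k$, we have
\begin{equation}\label{F}
0<F_k\le C(R_kT_k)^{-1},\qquad F_kL_k\le C(\eps_kR_k)^{-1}\to0 .
\end{equation}

\begin{Thm}\label{onebody}
There is a real normalized $\psi$ with $h\psi=0$ which satisfies \eqref{tail} and is nonzero almost everywhere. Moreover, there are $\psi_k,\phi_k\in H^2(\R^d)$ and $\sigma\in L^2(\R^d)$ such that:

{\rm(i)} $\psi_k\to\psi$ in $L^2$, and $\||x|^j\psi_k\|+\||x|^j\phi_k\|\le C_jR_k^j$ for all $j\ge0$;

{\rm(ii)} $L_kh_k\psi_k\to0$ weakly in $L^2$;

{\rm(iii)} $L_kh_k\phi_k\to\sigma$ in $L^2$, and $\langle\sigma,\psi\rangle\ne0$.
\end{Thm}

\begin{proof}
Proposition \ref{chain} gives
\begin{equation}\label{mass}
\int_{5b_{k-1}}^{5b_k}u^2\tau^{\mu/\beta}d\tau\le C\eps_k^2,\qquad
\int_0^{4b_k}w_k^2\,\tau^{\mu/\beta}d\tau\le CT_kA_k^{-2}\le CL_k^2 .
\end{equation}
In particular, $\int_t^\infty u^2\tau^{\mu/\beta}d\tau\le Ct^{-2s/\beta}$ for $t\ge1$. By Lemma \ref{lift}, $\rho\,u(\tau)$ is square integrable and is annihilated by $h$. Let $\psi=c_0\,\rho\,u(\tau)$ be its normalization. It is nonzero almost everywhere because the zeros of $u$ are isolated. By Lemma \ref{lift}(ii), (iii), a dyadic decomposition in $\tau$, and $s<1$,
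\[
\|\one_{\{|x|>R\}}\psi\|\le\|\one_{\{\tau>R^\beta\}}\psi\|+R^{-1}\||x|\one_{\{\tau\le R^\beta\}}\psi\|\le CR^{-s}.
\]

Let $\chi_k(\tau)=\chi(\tau/b_k-2)$, which equals $1$ for $\tau\le3b_k$ and $0$ for $\tau\ge4b_k$. Define
\[
\psi_k=\chi_k(\tau)\psi,\qquad \phi_k=L_k^{-1}\rho\,(\chi_kw_k)(\tau),\qquad \sigma=\rho\,|\nabla\tau|^2\theta(\tau).
\]
Then (i) follows from \eqref{mass} and Lemma \ref{lift}(ii), (iii). In the same way,
\[
\||x|\psi_k\|^2\le C+C\sum_{j\le k}\eps_j^2R_j^2\le C\eps_k^2R_k^2 .
\]
Hence $L_kF_kx_1\psi_k$ is bounded in $L^2$ by \eqref{F}. It tends to zero on compact sets, so it tends to zero weakly. By Lemma \ref{lift}(i) and Proposition \ref{chain}(ii), $\|L_kh\psi_k\|\le Cb_k^Ce^{-b_k/3}$. This proves (ii).

By Lemma \ref{lift}(i) and \eqref{wk},
\begin{align*}
L_kh_k\phi_k-\sigma={}&-\rho|\nabla\tau|^2(2\chi_k'w_k'+\chi_k''w_k)(\tau)+F_kL_k\one_{\{\tau\le5b_{k-1}\}}x_1\phi_k\\
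&+F_kL_k\one_{\{\tau>5b_{k-1}\}}\big(x_1-\beta^{-2}\tau^n|\nabla\tau|^2\big)\phi_k .
\end{align*}
The first term has norm at most $Cb_k^Ce^{-b_k/3}$ by Proposition \ref{chain}(iii). By Lemma \ref{lift}(ii), (iii), \eqref{F} and \eqref{mass}, the other two have norm at most
\[
C\eps_k^{-1}\big(R_{k-1}R_k^{-1}+R_k^{-\beta}\big).
\]
This tends to zero, because $s<\beta<1$ and $b_k\ge e^{cb_{k-1}}$. Finally, $u=1$ on $\supp\theta$, so $\langle\sigma,\psi\rangle\neq0$ by Lemma \ref{lift}(iv).

The functions $\psi_k,\phi_k$ belong to $H^2$, since they and their images under $h$ are in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s3}

We identify $X^a$ and $X_a$ isometrically with $\R^d$. Then $\br_1-\br_2$ is a multiple of $x$, and $\br_3-\br_2$ is a multiple of $y+\kappa x$, where $\kappa>0$ depends on the masses. Taking $V_{13}=0$, we may therefore realize
\[
H=h-\Delta_y+I(y+\kappa x),\qquad
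I(y)=\sum_{k\ge k_0}\frac{F_ky_1}{\kappa}\Big(\chi\Big(\frac{|y|}{L_k}\Big)-\chi\Big(\frac{|y|}{\sqrt{L_k}}\Big)\Big).
\]
We take $k_0$ so large that the terms are nonzero and have disjoint supports. Then
\begin{equation}\label{plateau}
I(y)=F_ky_1/\kappa\qquad\text{for }2\sqrt{L_k}\le|y|\le L_k .
\end{equation}
On the support of the $k$-th term, $|\del^\alpha I|\le C_\alpha F_kL_k^{1+\mu}|y|^{-\mu-|\alpha|}$. By \eqref{F} and the definition of $s$,
\begin{equation}\label{FL}
F_kL_k^{1+\mu}\le CR_k^{-1}T_k^{\mu}\eps_k^{-1-\mu}=C(R_k^{-s}/\eps_k)^{1+\mu}.
\end{equation}
For $s>0$ this is bounded, so $I\in\Gamma^{-\mu}$. For $s=0$ it is at most $C4^k\le Cb_{k-1}\le C\log L_k$, which gives the bounds required in part (ii). It remains to prove \eqref{empty}, in both cases at once.

\begin{proof}[\bf Outline of the proof]
Let $\Pi=|\psi\rangle\langle\psi|\otimes1$ and $\Psi(t)=e^{-itH}\Psi$. Suppose that
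\begin{equation}\label{hyp}
\|(1-\Pi)\Psi(t)\|\to0\qquad(t\to\infty).
\end{equation}
We must show that $\Psi=0$. While the third particle crosses the shell \eqref{plateau}, the pair evolves under $h_k$. Theorem \ref{onebody}(iii) then forces the component of $\Psi(t)$ along $\phi_k$ to change, which is incompatible with \eqref{hyp}. So the third particle cannot leave with nonzero velocity. Consequently $\Psi$ is a superposition of bound states of $H$, and these are excluded directly.
\end{proof}

The main step is the following proposition.

\begin{Prop}\label{key}
Assume \eqref{hyp}. Let $\delta>0$, and let $\chi_1\in C_0^\infty(\{0<|y|<1/2\})$ be real. Then $\|\chi_1(y/L_k)\Psi(\delta L_k)\|\to0$ as $k\to\infty$.
\end{Prop}

\begin{proof}[\bf Proof of \eqref{empty}]
We use the theorem on the asymptotic velocity (\cite{De}, \cite[Section 6.6]{DG}), which holds under Assumption \ref{ass} for every $\mu>0$. It provides a commuting family $P^+$ of self-adjoint operators such that
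\[
\slim_{t\to\infty}e^{itH}J\big((x,y)/t\big)e^{-itH}=J(P^+)\qquad\text{for }J\in C_0^\infty(X),
\]
and $\one_{\{0\}}(P^+)$ is the projection onto the closed span of the eigenvectors of $H$.

Assume \eqref{hyp}, and let $0<\epsilon<1$. Then $\|\one_{\{|x|>\epsilon t\}}\Psi(t)\|\to0$. Proposition \ref{key} with $\delta=\epsilon/4$ shows that $\|\one_{\{\epsilon t\le|y|\le t/\epsilon\}}\Psi(t)\|\to0$ along $t=\delta L_k$. Hence $J(P^+)\Psi=0$ for every $J\in C_0^\infty(X\setminus\{0\})$. Therefore $\Psi=\sum_j\Psi_j$, where $H\Psi_j=E_j\Psi_j$ and the $E_j$ are distinct.

The long-time average of $\|(1-\Pi)\Psi(t)\|^2$ is $\sum_j\|(1-\Pi)\Psi_j\|^2$. By \eqref{hyp} it vanishes, so $\Psi_j=\psi\otimes f_j$. Since $\psi\ne0$ almost everywhere, the eigenvalue equation gives
\[
I(y+\kappa x)f_j(y)=(E_j+\Delta)f_j(y)\qquad\text{for almost every }(x,y).
\]
As $I$ is not constant, this forces $f_j=0$. Hence $\Psi=0$.
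\end{proof}

To prove Proposition \ref{key} we need test states for the third particle. Let $\chi_2\in C_0^\infty(\R^d)$ be real, and let $g_k\in L^2(\R^d)$ with $\|g_k\|\le1$. Put $t_k=\delta L_k$ and
\[
f_k(t)=e^{-i(t-t_k)K_k}\chi_2(D_y)\chi_1(y/L_k)g_k,\qquad K_k=-\Delta_y+F_ky_1/\kappa .
\]

\begin{Lem}\label{sep}
There is $\delta'>0$ such that, for large $k$, for $t_k\le t\le t_k+\delta'L_k$, and for $\varphi=\psi_k$ or $\phi_k$,
\[
\|(H-i\del_t)(\varphi\otimes f_k(t))-h_k\varphi\otimes f_k(t)\|\le CL_k^{-2}.
\]
\end{Lem}

\begin{proof}
The vector to be estimated is $B_k\cdot(\varphi\otimes f_k(t))$, where
\[
B_k(x,y)=I(y+\kappa x)-F_k(y_1+\kappa x_1)/\kappa,\qquad |B_k|\le C\langle x\rangle\langle y\rangle .
\]
Choose $\epsilon\in(0,1/8)$ and $p_0>0$ with $\supp\chi_1\subset\{|y|\ge4\epsilon\}$ and $\supp\chi_2\subset\{|\xi|\le p_0\}$. Let $\delta'=\epsilon/(4p_0)$ and $t'=t-t_k$. By \eqref{plateau}, $B_k=0$ if $k$ is large, $\kappa|x|\le\epsilon L_k$, and $y$ lies in
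\[
\Sigma_k=\{2\epsilon L_k\le|y|\le3L_k/4\}.
\]

By integration by parts, the convolution kernel of $e^{it'\Delta}\chi_2(D_y)$ is $O(|y|^{-j})$ for every $j$ in the region $|y|\ge\epsilon L_k$. By the Avron--Herbst formula \cite{AH}, $|e^{-it'K_k}g|$ is a translate of $|e^{it'\Delta}g|$ by a distance $t'^2F_k/\kappa$. This distance is $o(L_k)$ by \eqref{FL}. Hence
\[
\|\langle y\rangle\one_{\{y\notin\Sigma_k\}}f_k(t)\|\le C_jL_k^{-j}\ \text{ for all }j,\qquad \|\langle y\rangle f_k(t)\|\le CL_k .
\]
Since $R_k^{1+\mu/2}\le L_k$, Theorem \ref{onebody}(i) gives $\|\langle x\rangle\one_{\{\kappa|x|>\epsilon L_k\}}\varphi\|\le C_jL_k^{-j}$ for all $j$, and $\|\langle x\rangle\varphi\|\le CL_k$. The assertion follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{key}]
All terms $o(1)$ below refer to $k\to\infty$ and are uniform for $t_k\le t\le t_k+\delta'L_k$. For $\varphi\in L^2(\R^d)$ write
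\[
a_k(\varphi,t)=\langle\varphi\otimes f_k(t),\Psi(t)\rangle,\qquad \gamma_k(t)=a_k(\psi,t).
\]
By \eqref{hyp}, for every bounded sequence $\varphi_k$,
\begin{equation}\label{proj}
a_k(\varphi_k,t)=\langle\varphi_k,\psi\rangle\gamma_k(t)+o(1).
\end{equation}
For $\varphi_k=\psi_k$ or $\phi_k$, the sequence $L_kh_k\varphi_k$ is bounded by Theorem \ref{onebody}. So Lemma \ref{sep} and \eqref{proj} give
\begin{equation}\label{der}
iL_k\frac{d}{dt}a_k(\varphi_k,t)=\langle L_kh_k\varphi_k,\psi\rangle\gamma_k(t)+o(1).
\end{equation}

First take $\varphi_k=\psi_k$. The right side of \eqref{der} is $o(1)$ by Theorem \ref{onebody}(ii). Integrating, and using $\psi_k\to\psi$, we get
\[
\gamma_k(t)=\gamma_k(t_k)+o(1).
\]
Next take $\varphi_k=\phi_k$. By the last relation and \eqref{proj},
\[
a_k(\phi_k,t_k+\delta'L_k)-a_k(\phi_k,t_k)=o(1).
\]
By \eqref{der} and Theorem \ref{onebody}(iii), the same difference equals $-i\delta'\langle\sigma,\psi\rangle\gamma_k(t_k)+o(1)$. Hence $\gamma_k(t_k)\to0$.

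The sequence $g_k$ was arbitrary, so $\|\Pi\,\chi_1(y/L_k)\chi_2(D_y)\Psi(t_k)\|\to0$. The projection $\Pi$ commutes with both cut-offs and can be dropped by \eqref{hyp}. Finally, let $\chi_2(\xi)=\chi(|\xi|/p)$. Then $\sup_t\|(1-\chi_2(D_y))\Psi(t)\|\to0$ as $p\to\infty$. This is clear for $\Psi\in D(H)=H^2(X)$, and follows in general by density. The proposition, and with it Theorem \ref{main}, is proved.
\end{proof}

\section{Proof of Theorem \ref{exist}}\label{s4}

We use the function constructed by Yafaev \cite{Ya1}. It is a smooth function $Y>0$ on $X^a\setminus\{0\}$, homogeneous of degree one, with nonnegative Hessian. In a conic neighborhood of each collision plane $\{\br_i=\br_j\}\subset X^a$, it depends only on the orthogonal projection of $x$ onto that plane. In this neighborhood $\nabla Y\cdot\nabla V_{ij}=0$, and outside it $|\br_i-\br_j|\ge c|x|$. Writing $H^a=-\Delta+V^a$, we therefore have
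\begin{equation}\label{yaf}
|\nabla Y\cdot\nabla V^a|\le C|x|^{-1-\mu}.
\end{equation}
Set $\mathcal N(R)=\|\one_{\{Y>R\}}\psi\|$. Since $Y\asymp|x|$, \eqref{dini} says that $\int_1^\infty R^{s-1}\mathcal N(R)dR<\infty$. If $X^a=\{0\}$, the terms involving $x$ below are absent.

\begin{Lem}\label{vir}
For $R\ge1$, $\ \|\one_{\{R\le Y\le2R\}}\nabla Y\cdot\nabla\psi\|\le CR^{-\mu/2}\mathcal N(R/2)$.
\end{Lem}

\begin{proof}
Choose a smooth convex function $\gamma$ vanishing on $(-\infty,1/2]$, such that $\gamma''$ has compact support and $\gamma''\ge1$ on $[1,2]$. Let $G=R\gamma(Y/R)$. The derivatives of $G$ are bounded, and $\psi$ lies in every Sobolev space. Pair $(H^a-E)\psi=0$ with $\nabla G\cdot\nabla\psi+\frac12(\Delta G)\psi$ and take the real part. This gives the virial identity
\[
\int\sum_{i,j}\del_i\del_jG\;\del_i\psi\,\del_j\bar\psi\,dx=\int\Big(\frac14\Delta^2G+\frac12\nabla G\cdot\nabla V^a\Big)|\psi|^2dx .
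\]
The Hessian of $G$ is at least $R^{-1}\one_{\{R\le Y\le2R\}}\nabla Y\otimes\nabla Y$. By \eqref{yaf}, the right side is at most $CR^{-1-\mu}\mathcal N(R/2)^2$.
\end{proof}

By density it suffices to treat $\hat f\in C_0^\infty(\mathcal O)$. Put $f_t=e^{-iS(t,D_y)}f$. Choose $\chi_0\in C_0^\infty(X_a')$ equal to $1$ near $2\supp\hat f$, and set $W_t(y)=\chi_0(y/t)I_a(0,y)$. The next lemma is the standard one-body estimate (compare \cite{Ho}).

\begin{Lem}\label{cook}
The norms $\|(1-\chi_0(y/t))f_t\|$ and $\|(W_t(y)-\Delta_y-\del_tS(t,D_y))f_t\|$ are integrable at $t=\infty$.
\end{Lem}

\begin{proof}
For $\xi$ near $\supp\hat f$, $y/t\in\supp(1-\chi_0)$ and large $t$, we have $|y-\nabla_\xi S|\ge c(t+|y|)$. By non-stationary phase, the first norm decays faster than any power of $t$.

By Definition \ref{mod}, $\del_tS=|\xi|^2+W_t(\nabla_\xi S)+O(t^{-1-\delta})$ on $\supp\hat f$. It remains to estimate $(W_t(y)-W_t(\nabla_\xi S(t,D_y)))f_t$. Cutting off $S-t|\xi|^2$ away from $\supp\hat f$, we may assume that $|\nabla_\xi^2S|\le Ct$ everywhere. In the momentum representation, $e^{iS}\big(e^{ip\cdot y}-e^{ip\cdot\nabla_\xi S}\big)e^{-iS}$ maps $\hat f$ to
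\[
e^{i(S(t,\xi)-S(t,\xi-p))}\hat f(\xi-p)-e^{ip\cdot\nabla_\xi S(t,\xi)}\hat f(\xi).
\]
This has norm at most $C(t|p|^2+|p|)$. The function $W_t$ is supported in $|y|\le Ct$, and $|\del^\alpha W_t|\le C_\alpha t^{-\mu-|\alpha|}$. Hence $\int|p|^j|\hat W_t(p)|dp\le C_jt^{-\mu-j}$. Integrating in $p$ gives the bound $Ct^{-1-\mu}$.
\end{proof}

\begin{proof}[\bf Existence, isometry and intertwining property]
Let
\[
\omega=\frac{2+2\mu}{4+\mu}<1,\qquad R=R(t)=t^\omega,\qquad \psi_t=\chi(Y/R)\psi .
\]
The definition of $s$ gives
\begin{equation}\label{expo}
1/\omega-1-\mu/2=s,\qquad \mu/\omega=1-s .
\end{equation}
Let $\Phi(t)=e^{-itE}\psi_t\otimes f_t$. Since $\psi_t\to\psi$, it suffices by Cook's method to show that $\|(H-i\del_t)\Phi(t)\|$ is integrable at infinity. By Lemma \ref{cook}, this norm is bounded, up to integrable terms, by
\[
C\|(H^a-E)\psi_t\|+C\|\del_t\psi_t\|+\|(I_a(x,y)-I_a(0,y))\chi_0(y/t)\,\psi_t\otimes f_t\| .
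\]

By Lemma \ref{vir}, the first term is at most $CR^{-1-\mu/2}\mathcal N(R/2)$. The second is at most $Ct^{-1}\mathcal N(R)$. We change variables from $t$ to $R$ and use \eqref{expo} and $s\ge0$. Both time integrals are then bounded by $C\int_1^\infty R^{s-1}\mathcal N(R/2)dR<\infty$.

In the third term $|x|\le CR=o(t)$ and $y/t\in\supp\chi_0$. So $|I_a(x,y)-I_a(0,y)|\le Ct^{-1-\mu}|x|$ there. By Minkowski's inequality, this term is at most $Ct^{-1-\mu}\int_0^{2R(t)}\mathcal N(r)dr$. By Fubini's theorem and \eqref{expo}, its time integral is at most
\[
C\int_0^\infty\min(1,r^{-\mu/\omega})\,\mathcal N(r)\,dr\le C+C\int_1^\infty r^{s-1}\mathcal N(r)\,dr<\infty .
\]

Thus the limit \eqref{wo} exists. It is isometric, being a strong limit of isometries. For fixed $t'$ and $\xi\in\mathcal O$, Definition \ref{mod} gives $S(t+t',\xi)-S(t,\xi)\to t'|\xi|^2$ as $t\to\infty$. By dominated convergence this yields the intertwining relation, and Theorem \ref{exist} is proved.
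\end{proof}

\end{document}
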